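\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=3.1cm]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newenvironment{pf}{\noindent\textit{Proof:}}{\hfill$\Box$\medskip}

\title{\large\textbf{THE POINTWISE ERGODIC THEOREM IN $L^1$ FOR ARBITRARY GROUPS AND ALONG A SINGLE WORD}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every locally compact second countable group is exhausted by compact sets whose uniform averages satisfy the pointwise ergodic theorem in $L^1$ for all probability preserving actions. A countable group with an infinite abelian subgroup can even be enumerated so that Birkhoff's theorem holds along the enumeration. We also remove the randomness from Kakutani's theorem: there is one infinite word along which the ergodic averages of every integrable function, under every family of measure preserving transformations, converge almost everywhere to the expected limit. A Markov chain with countable state space has such a word among its paths if and only if it is strictly irreducible. These results come from one maximal inequality. Finally, we answer a question of Lummerzheim, Pogorzelski and Zimmermann by showing that their integrated random ergodic theorem fails in $L^1$.
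\end{abstract}

\section{Introduction}

Let $(T_y)_{y\in E}$ be measure preserving transformations of a probability space $(X,\mu)$. They need not commute or be invertible. Let $\Sigma$ be the $\sigma$-algebra of their common invariant sets. A sequence $\omega\in E^{\mathbb N_0}$ determines the compositions $T^i_\omega:=T_{\omega_{i-1}}\circ\dots\circ T_{\omega_0}$, and one would like to know when
\begin{equation}\label{birk}
\frac1n\sum_{i=0}^{n-1}f\circ T_\omega^i\longrightarrow\E[f|\Sigma]\quad\text{a.e. for all }f\in L^1(\mu).
\end{equation}
Kakutani \cite{Kak51} and Ryll-Nardzewski \cite{Ryll55} proved this convergence for almost every realization $\omega$ of an i.i.d.\ process. Bufetov \cite{Buf00} treated strictly irreducible Markov chains with finitely many states. Lummerzheim, Pogorzelski and Zimmermann \cite{LPZ22} extended his result to arbitrary state spaces and proved that strict irreducibility characterizes ergodicity of the associated skew products.

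In these theorems the exceptional set of sequences depends on the transformations, and this cannot be avoided. Already for a fair choice between $T$ and $T^{-1}$, almost every $\omega$ fails for some $T$, as Lacey, Petersen, Rudolph and Wierdl showed \cite{LPRW94}. One can integrate over $\omega$ instead. This yields weighted averages, which by \cite[Theorem 5.2]{LPZ22} converge almost everywhere for $f\in L\log L$. The authors ask whether $L^1$ suffices.

Behind both issues lies a basic problem on group actions, surveyed in \cite{Nev06}: to find \emph{sets} in a group over which one can average as in Birkhoff's theorem. For amenable groups Lindenstrauss \cite{Lin01} solved it in $L^1$. For non-amenable groups, the theorems on spheres and shells in \cite{NS94}, \cite{Buf02}, \cite{BN13} and \cite{BKS18} require $f\in L^p$ with $p>1$, or $f\in L\log L$. Tao \cite{Tao15} showed that the spherical theorem is false in $L^1$ for the free group. We know of no earlier sequence of finite sets in a non-abelian free group that is good for all actions and all integrable functions.

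The main goal of this paper is to solve the existence problem in $L^1$ for all groups. We prove the following.
\begin{itemize}
\item Every locally compact second countable group has an exhaustion by compact sets that satisfies the weak type $(1,1)$ inequality and the pointwise ergodic theorem in $L^1$ (Theorem \ref{groups}).
\item If a countable group contains an infinite abelian subgroup, the sets can be made to grow by one element at a time (Theorem \ref{enum}).
\item For countable $E$ there is a single sequence $\omega$ for which \eqref{birk} holds for \emph{all} families $(T_y)$. It can be chosen among the generic paths of a given irreducible stationary Markov chain exactly when the chain is strictly irreducible (Theorem \ref{words}).
\item The question of \cite{LPZ22} has a negative answer, and $L\log L$ is optimal there (Theorem \ref{counter}).
\end{itemize}

The first three results rest on Theorem \ref{main}, which upgrades an estimate of operator norms on $L^2$ to a weak type $(1,1)$ inequality. One consequence is that every asymptotically trivial sequence of probability measures on a countable monoid has a subsequence that is good in $L^1$ (Corollary \ref{subseq}). For F{\o}lner sequences in groups this is due to Lindenstrauss. On $\mathbb Z$ it is due to Bellow, Jones and Rosenblatt \cite{BJR92} for $p>1$, and to LaVictoire \cite{LaV11} for $p=1$. These two endpoint results are the closest predecessors of ours. Their proofs transfer the problem to the group and use a covering lemma or a Calder\'on--Zygmund decomposition there, which is not possible without amenability.

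We work on $X$ instead and use the filling scheme of Chacon and Ornstein \cite{CO60}. Its continuous counterpart, partial balayage, was recently applied to the heat maximal operator by Spector and Stockdale \cite{SS26}. We also split functions according to their height, a device familiar from \cite{Chr88} and \cite{LaV11}. The main step is to show that the mass still moving in the filling scheme either settles at the current scale or cannot be reached from outside a small set.

\medskip

The paper is organized as follows. Section \ref{prelim} fixes notation. Section \ref{trivial} introduces asymptotic triviality and derives it from strict irreducibility. Section \ref{maxi} contains the maximal inequality, and Section \ref{ergodic} the ergodic theorems and the counterexample.

\section{Preliminaries}\label{prelim}

Functions are real-valued. Let $\Gamma$ be a countable monoid with identity $e$. An \emph{action} of $\Gamma$ is a family $(T_g)_{g\in\Gamma}$ of measure preserving maps of a probability space $(X,\mu)$ whose Koopman operators $U_gf:=f\circ T_g$ satisfy $U_e=I$ and $U_{gh}=U_gU_h$. For a group acting on the left we take $T_gx=g^{-1}x$. An action of the monoid $E^*$ of finite words over a countable set $E$ is simply a family $(T_y)_{y\in E}$, and the word $\omega[0,i):=\omega_0\cdots\omega_{i-1}$ then acts as $T^i_\omega$. We write $\Sigma$ for the $\sigma$-algebra of sets that are invariant under all $T_g$ up to null sets.

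For $\beta\in\ell^1(\Gamma)$ put $U_\beta:=\sum_g\beta(g)U_g$. We fix a probability measure $p$ on $\Gamma$ with full support and put $P:=U_p$. Both $P$ and $P^*$ are Markov operators, that is, they are positive and preserve constants and integrals. As the $U_g$ are isometries, we have for $h\in L^2$
\begin{equation}\label{dirichlet}
\sum_g p(g)\|U_gh-h\|_2^2=2\langle h,h-P^*h\rangle,\qquad \|h-U_g^*h\|_2\le\|U_gh-h\|_2 .
\end{equation}
Hence the fixed vectors of $P^*$ are the $\Sigma$-measurable functions, and $(I-P)L^2$ is dense in $\{f\in L^1:\E[f|\Sigma]=0\}$. We shall use Hopf's inequality, see \cite{Kre85}: every Markov operator $Q$ satisfies
\begin{equation}\label{hopf}
\mu\Big(\sup_n\frac1n\sum_{k<n}Q^k|f|>\lambda\Big)\le\frac{\|f\|_1}{\lambda}.
\end{equation}

A countable family $\cA$ of probability measures on $\Gamma$ has \emph{weak type $K$}, where $K\ge1$, if in every action
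\[
\mu\big(\sup_{\alpha\in\cA}|U_\alpha f|>\lambda\big)\le K\|f\|_1/\lambda\qquad(f\in L^1,\ \lambda>0).
\]
Applying this at level $\lambda/2$ to $f\one_{\{|f|>\lambda/2\}}$ and integrating in $\lambda$ gives
\begin{equation}\label{ltwo}
\big\|\sup_{\alpha\in\cA}|U_\alpha f|\big\|_2^2\le 8K\|f\|_2^2 .
\end{equation}
A sequence $(\beta_n)$ of probability measures is \emph{good} if it has weak type $K$ for some $K$, and if $U_{\beta_n}f\to\E[f|\Sigma]$ almost everywhere for every action and every $f\in L^1$. Goodness passes to any sequence $(\beta_n')$ of probability measures with $c:=\sum_n\|\beta_n-\beta_n'\|_1<\infty$, because $\sum_n|U_{\beta_n-\beta_n'}f|$ has integral at most $c\|f\|_1$.

\section{Asymptotic triviality and strict irreducibility}\label{trivial}

The F{\o}lner condition asks that $\beta*\delta_g$ be close to $\beta$ in $\ell^1$. We ask this only in operator norm.

\begin{definition}
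For a probability measure $\beta$ on $\Gamma$ let
\[
d_g(\beta):=\sup\|U_\beta(I-U_g)\|_{L^2\to L^2},\qquad d(\beta):=\sum_gp(g)\,d_g(\beta),
\]
where the supremum is over all actions. A sequence $(\beta_n)$ is \emph{asymptotically trivial} if $d(\beta_n)\to0$, or equivalently if $d_g(\beta_n)\to0$ for every $g$.
\end{definition}

For $\Gamma=\mathbb Z$ this says that the Fourier transforms tend to zero locally uniformly off the trivial character, which is the hypothesis of \cite{LaV11}. In general we have
\[
\|U_\beta(I-P)\|\le d(\beta),\qquad |d(\beta)-d(\beta')|\le2\|\beta-\beta'\|_1,\qquad d_g(\beta)\le\|\beta*\delta_g-\beta\|_1 .
\]
Moreover $d_{gh}\le d_g+d_h$, since $I-U_{gh}=(I-U_h)+(I-U_g)U_h$. We write $\beta_B$ for the uniform measure on a finite set $B$.

Unlike the F{\o}lner condition, asymptotic triviality can be achieved by sets in every group. The next lemma applies in particular to an infinite countable group $G=\Gamma$ with $V=\{e\}$.

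\begin{lemma}\label{sets}
Let $\Gamma$ be a countable dense subgroup of a noncompact locally compact group $G$, let $V\subseteq G$ be compact and nonempty, and let $\varepsilon>0$. There are arbitrarily large finite sets $B\subseteq\Gamma$ such that $d(\beta_B)\le\varepsilon$ and the sets $bV$, $b\in B$, are pairwise disjoint.
\end{lemma}

\begin{pf}
Let $\sigma_n:=\frac1n\sum_{k<n}p^{*k}$. If $\|w\|_2\le1$, then $h:=U_{\sigma_n}^*w$ satisfies $\|h\|_2\le1$ and $\|h-P^*h\|_2\le2/n$. By \eqref{dirichlet} and duality, $d_g(\sigma_n)^2\le4/(np(g))$. Thus $d(\sigma_n)\to0$. Approximating in $\ell^1$, we find $g_1,\dots,g_s\in\Gamma$, not necessarily distinct, such that $\sigma:=\frac1s\sum_k\delta_{g_k}$ has $d(\sigma)\le\varepsilon/2$.

Every compact subset of $G$ has infinitely many pairwise disjoint left translates by elements of $\Gamma$. Fix $H\ge16/\varepsilon^2$ and put $C:=\{g_1,\dots,g_s\}V$. Choose $a_1,\dots,a_H\in\Gamma$ so that the sets $a_iC$ are disjoint. Then choose $c_\tau\in\Gamma$, for $\tau\in\{1,\dots,s\}^H$, so that the sets $c_\tau\bigcup_ia_iC$ are disjoint. The set
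\[
B:=\{c_\tau a_ig_{\tau_i}:\ \tau\in\{1,\dots,s\}^H,\ 1\le i\le H\}
\]
has $Hs^H$ elements and the required disjointness. For uniformly distributed $\tau$ the vectors $U_{a_i}U_{g_{\tau_i}}v$ are independent with means $U_{a_i}U_\sigma v$. Since the $U_{c_\tau}$ are isometries, convexity gives
\[
\|U_{\beta_B}v\|_2^2\le\E_\tau\Big\|\frac1H\sum_iU_{a_i}U_{g_{\tau_i}}v\Big\|_2^2\le\|U_\sigma v\|_2^2+\frac{\|v\|_2^2}{H}.
\]
Taking $v=(I-U_g)h$, we obtain $d(\beta_B)\le d(\sigma)+2/\sqrt H\le\varepsilon$.
\end{pf}

We turn to Markov chains. Let $\pi$ be an irreducible stochastic matrix on a countable set $E$ with invariant probability vector $m$, and let $\nu$ be the Markov measure. Following \cite{LPZ22}, a set $B\subseteq E$ is \emph{deterministic} if $\pi(y,B)\in\{0,1\}$ for all $y$. The chain is \emph{strictly irreducible} if $\emptyset$ and $E$ are the only such sets. Write $z\sim z'$ if $\pi(y,z)\pi(y,z')>0$ for some $y$. The deterministic sets are the unions of components of the graph $(E,\sim)$, so strict irreducibility means that this graph is connected.

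A sequence $\omega$ is \emph{admissible} if $\pi(\omega_i,\omega_{i+1})>0$ for all $i$. It is \emph{generic} if every finite word occurs in it with frequency equal to the $\nu$-measure of the corresponding cylinder. Almost every sequence has both properties.

\begin{proposition}\label{generic}
If the chain is strictly irreducible and $\omega$ is generic, then the measures $\beta_n:=\frac1n\sum_{i<n}\delta_{\omega[0,i)}$ on $E^*$ are asymptotically trivial.
\end{proposition}

\begin{pf}
It suffices to show that $d_y(\beta_n)\to0$ for each letter $y$. Put
\[
M_h:=\int U_{\xi[0,h)}\,d\nu(\xi),\qquad \overline M_k:=\frac1k\sum_{h<k}M_h .
\]
We first claim that $\eta_k:=\sup\|\overline M_k(I-U_y)\|\to0$, the supremum being over all actions.

On $\ell^2(E,m;L^2(\mu))$ consider Bufetov's operator $\mathbf PF(z):=U_z\sum_{z'}\pi(z,z')F(z')$, which is a contraction. If $J$ denotes the inclusion of the constant maps, then $M_h=J^*\mathbf P^hJ$. For $\|w\|_2\le1$ let $F:=\frac1k\sum_{h<k}(\mathbf P^*)^hJw$. Then $\|F\|\le1$ and
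\[
\sum_{z,z'}m(z)\pi(z,z')\|F(z)-U_zF(z')\|_2^2=2\langle F,F-\mathbf P^*F\rangle\le\frac4k .
\]
The following limits as $k\to\infty$ are uniform in the action and in $w$. If $\pi(z,z')>0$, then $\|F(z)-U_zF(z')\|_2\to0$. As $U_z$ is isometric, $\|F(z')-F(z'')\|_2\to0$ whenever $z'\sim z''$. By connectedness this holds for every pair of states.

Let $\overline F:=J^*F=\sum_zm(z)F(z)=\overline M_k^{\,*}w$. We have $\|F(z)\|_2\le m(z)^{-1/2}$, and by Cauchy--Schwarz the states outside a finite set $E_0$ contribute at most $m(E\setminus E_0)^{1/2}$ to $\overline F$. Hence $\|\overline F-F(z)\|_2\to0$ for every $z$. Choosing $z'$ with $\pi(y,z')>0$, we conclude that $\|\overline F-U_y\overline F\|_2\to0$. The claim follows from \eqref{dirichlet} by duality.

We now use van der Corput's argument. Fix $H$, put $R(\xi):=\frac1H\sum_{h<H}U_{\xi[0,h)}$ and let $\theta$ be the shift. The operator $U_{\beta_n}$ is within $2H/n$ in norm of $\frac1n\sum_{i<n}U_{\omega[0,i)}R(\theta^i\omega)$, and
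\[
\Big\|\frac1n\sum_{i<n}U_{\omega[0,i)}R(\theta^i\omega)v\Big\|_2^2\le\frac1n\sum_{i<n}\|R(\theta^i\omega)v\|_2^2 .
\]
The empirical distribution of the words of length $H$ in $\omega$ converges pointwise to a probability vector, hence in total variation. So the right side converges, uniformly in the action and in $\|v\|_2\le2$, to
\[
\int\|R(\xi)v\|_2^2\,d\nu(\xi)=\frac1{H^2}\sum_{h,h'<H}\langle M_{|h-h'|}v,v\rangle\le\frac2{H^2}\sum_{k=1}^Hk\,\langle\overline M_kv,v\rangle .
\]
With $v=(I-U_y)w$ this gives $\limsup_nd_y(\beta_n)^2\le4H^{-2}\sum_{k\le H}k\eta_k$, which tends to zero as $H\to\infty$.
\end{pf}

\section{The maximal inequality}\label{maxi}

Our averages will be grouped into stages. Within one stage a maximal inequality is assumed, and the task is to treat all stages at once.

\begin{definition}
A \emph{stage} is a pair $(\cA,\beta)$, where $\beta$ is a finitely supported probability measure on $\Gamma$ and $\cA$ is a finite family of such measures. For a sequence $(\cA_j,\beta_j)_{j\ge1}$ of stages put
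\[
S_jf:=\max_{\alpha\in\cA_j}|U_\alpha U_{\beta_j}f|,\qquad W_j:=\bigcup_{\alpha\in\cA_j}\operatorname{supp}(\alpha*\beta_j),
\]
and define integers by
\[
t_{-1}=t_0:=1,\qquad t_j:=2t_{j-1}+\Big\lceil2^j\sum_{g\in W_j}\frac1{p(g)}\Big\rceil .
\]
The sequence is \emph{well spaced} if $d(\beta_j)\le2^{-j}t_{j-2}^{-2}$ for all $j\ge1$.
\end{definition}

The bound on $d(\beta_j)$ involves only the stages up to $j-2$. We may therefore choose $\beta_j$ \emph{before} $\cA_{j-1}$. This will let us pass from one stage to the next without a jump.

\begin{theorem}\label{main}
Let $(\cA_j,\beta_j)$ be a well spaced sequence of stages in which every $\cA_j$ has weak type $K$. Then for every action, every $f\in L^1$ and every $\lambda>0$,
\[
\mu\big(\sup_jS_jf>\lambda\big)\le200K\,\frac{\|f\|_1}{\lambda}.
\]
Moreover, $S_j\big(f-\E[f|\Sigma]\big)\to0$ almost everywhere.
\end{theorem}

\begin{pf}
Let $f\ge0$. By homogeneity it suffices to show that $\sup_jS_jf\le4$ outside a set of measure $47K\|f\|_1$. Each $S_j$ is sublinear, is monotone on nonnegative functions, and satisfies
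\begin{equation}\label{stage}
S_j\one=\one,\qquad\mu(S_jh>1)\le K\|h\|_1,\qquad\|S_jh\|_2^2\le8K\|U_{\beta_j}h\|_2^2 .
\end{equation}
For each $j$ write $f=f_j^{\rm lo}+f_j^{\rm mid}+f_j^{\rm hi}$, where the three terms are the restrictions of $f$ to $\{f\le t_{j-2}\}$, $\{t_{j-2}<f\le t_j\}$ and $\{f>t_j\}$.

\medskip
\emph{Step 1: the high and middle parts.} The value $S_jh(x)$ depends only on the values $h(T_gx)$ with $g\in W_j$. Since $|W_j|\le t_j$ and $t_j\ge2t_{j-1}$,
\begin{equation}\label{e1}
\sum_j\mu(S_jf_j^{\rm hi}>0)\le\sum_jt_j\,\mu(f>t_j)\le2\|f\|_1 .
\end{equation}
Each number lies in at most two of the intervals $(t_{j-2},t_j]$, so \eqref{stage} gives
\begin{equation}\label{e2}
\sum_j\mu(S_jf_j^{\rm mid}>1)\le2K\|f\|_1 .
\end{equation}

\emph{Step 2: the filling scheme.} For $h\ge0$ put
\[
\Phi h:=\min(h,1)+P(h-1)_+ .
\]
Thus mass up to height one settles, and the excess moves on. The map $\Phi$ is monotone, preserves integrals, and preserves any bound $h\le t$ with $t\ge1$. It also satisfies $h-\Phi h=(I-P)(h-1)_+$.

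Write $t=t_{j-2}$. Telescoping gives
\[
f_j^{\rm lo}=\Phi^tf_j^{\rm lo}+(I-P)v_j,\qquad v_j:=\sum_{n<t}(\Phi^nf_j^{\rm lo}-1)_+ .
\]
Each summand of $v_j$ is bounded by $t$ and has integral at most $\|f\|_1$. Hence $\|v_j\|_2^2\le t^3\|f\|_1$. By \eqref{stage} and the spacing condition,
\begin{equation}\label{e3}
\sum_j\mu\big(S_j(I-P)v_j>1\big)\le\sum_j8K\,d(\beta_j)^2t_{j-2}^3\|f\|_1\le3K\|f\|_1 .
\end{equation}
Let $r_n:=(\Phi^nf-1)_+$ be the mass that is still moving at time $n$ in the scheme started from $f$ itself. By monotonicity $\Phi^tf_j^{\rm lo}\le1+r_t$, so
\begin{equation}\label{low}
S_jf_j^{\rm lo}\le S_j(I-P)v_j+1+S_jr_{t_{j-2}} .
\end{equation}

Since $\Phi h\ge\min(h,1)$, the sets $\{\Phi^nf\ge1\}$ increase with $n$. Their union $\Omega$ therefore has measure at most $\|f\|_1$. Every $r_n$ vanishes off $\Omega$, and $r_{n+1}\le Pr_n$. In particular $\|r_n\|_1$ is nonincreasing, and
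\begin{equation}\label{survive}
\|r_{n+k}\|_1\le\int\one_\Omega\,P^kr_n\,d\mu=\int r_n\,(P^*)^k\one_\Omega\,d\mu\qquad(k\ge0).
\end{equation}
Put
\[
l_j:=t_j-t_{j-2},\qquad\phi_j:=\frac1{l_j}\sum_{k<l_j}(P^*)^k\one_\Omega,
\]
so that $0\le\phi_j\le1$. We split $r_{t_{j-2}}=\rho_j+\rho_j'$, where $\rho_j$ is the restriction to $\{\phi_j\le\frac12\}$.

\medskip
\emph{Step 3: the mass $\rho_j$ settles.} Average \eqref{survive} over $k<l_j$ with $n=t_{j-2}$. This yields $\|r_{t_j}\|_1\le\int r_{t_{j-2}}\phi_j\,d\mu$, and hence
\[
\tfrac12\|\rho_j\|_1\le\int r_{t_{j-2}}(1-\phi_j)\,d\mu\le\|r_{t_{j-2}}\|_1-\|r_{t_j}\|_1 .
\]
The right sides add up to at most $2\|f\|_1$. By \eqref{stage},
\begin{equation}\label{e4}
\sum_j\mu(S_j\rho_j>1)\le4K\|f\|_1 .
\end{equation}

\emph{Step 4: the mass $\rho_j'$ is out of reach.} If $S_j\rho_j'(x)>0$, then $\phi_j(T_gx)>\frac12$ for some $g\in W_j$. So either $\phi_j(x)>\frac14$, or $|U_g\phi_j-\phi_j|(x)>\frac14$ for some $g\in W_j$. By \eqref{hopf},
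\begin{equation}\label{e5}
\mu\big(\sup_j\phi_j>\tfrac14\big)\le4\mu(\Omega)\le4\|f\|_1 .
\end{equation}
Next, $\phi_j-P^*\phi_j\le\one_\Omega/l_j$, so \eqref{dirichlet} gives
\[
\|U_g\phi_j-\phi_j\|_2^2\le\frac{2\mu(\Omega)}{p(g)\,l_j}.
\]
By the definition of $t_j$ we have $l_j\ge2^j\sum_{g\in W_j}1/p(g)$. Therefore
\begin{equation}\label{e6}
\sum_j\sum_{g\in W_j}\mu\big(|U_g\phi_j-\phi_j|>\tfrac14\big)\le\sum_j32\cdot2^{-j}\mu(\Omega)\le32\|f\|_1 .
\end{equation}

The exceptional sets in \eqref{e1}, \eqref{e2}, \eqref{e3}, \eqref{e4}, \eqref{e5} and \eqref{e6} have total measure at most $(38+9K)\|f\|_1\le47K\|f\|_1$. Outside of them we have, for every $j$, that $S_jf_j^{\rm hi}=0$, that $S_jf_j^{\rm mid}\le1$, and by \eqref{low} that $S_jf_j^{\rm lo}\le3$. This proves the maximal inequality.

\medskip
\emph{Step 5: convergence.} If $f=(I-P)h$ with $h\in L^2$, then
\[
\sum_j\|S_jf\|_2^2\le8K\sum_jd(\beta_j)^2\|h\|_2^2<\infty,
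\]
so $S_jf\to0$ almost everywhere. The maximal inequality extends this to the $L^1$-closure of such functions, which is the kernel of $\E[\,\cdot\,|\Sigma]$.
\end{pf}

\begin{corollary}\label{subseq}
Every asymptotically trivial sequence of probability measures on a countable monoid has a good subsequence.
\end{corollary}

\begin{pf}
Let $(\sigma_n)$ be the sequence and take $\cA_j=\{\delta_e\}$. Recursively choose $n_j>n_{j-1}$ and a finitely supported probability measure $\beta_j$ with $\|\beta_j-\sigma_{n_j}\|_1\le2^{-j}$ and $d(\beta_j)\le2^{-j}t_{j-2}^{-2}$. Then $(\beta_j)$ is good by Theorem \ref{main}, and hence so is $(\sigma_{n_j})$.
\end{pf}

To avoid passing to a subsequence, we repeat each average until the next one has become comparatively short.

\begin{proposition}\label{concat}
Let $(g_n)_{n\ge1}$ be a sequence in $\Gamma$ that is divided into consecutive segments. Suppose that the $j$-th segment consists of $n_j$ blocks $(a_{j,i}\,b)_{b\in B_j}$, $i=1,\dots,n_j$, with $B_j\subseteq\Gamma$ finite, followed by at most one extra term. Put
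\[
\cA_j:=\Big\{\frac1k\sum_{i\le k}\delta_{a_{j,i}}:\ 1\le k\le n_j\Big\}.
\]
Assume that the stages $(\cA_j,\beta_{B_j})$ are well spaced, that all $\cA_j$ have weak type $K$, and that $n_j\ge2^j|B_{j+1}|$. Then the measures $\frac1N\sum_{n\le N}\delta_{g_n}$ are good.
\end{proposition}

\begin{pf}
Suppose that the first $N$ terms end in the $j$-th segment and contain $k$ of its blocks completely. Write $\sum_{n\le N}U_{g_n}f=Y_1+Y_2+Y_3$, where the three sums run over the complete blocks, the incomplete block and the extra terms. Then
\[
|Y_1|\le\sum_{i<j}n_i|B_i|\,S_if+k|B_j|\,S_jf,
\]
and the coefficients add up to at most $N$. For $j\ge2$ we have $N\ge n_{j-1}\ge2^{j-1}|B_j|$. Hence, for every $j$,
\[
|Y_2|\le(k+1)|B_j|\,S_j|f|\le(1+|B_1|)\,N\,S_j|f| .
\]
The extra term $g^{(i)}$ of the $i$-th segment has index at least $2^i$. So $|Y_3|/N\le\sum_i2^{-i}|U_{g^{(i)}}f|$, whose integral is at most $\|f\|_1$. The weak type inequality now follows from Theorem \ref{main}.

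It remains to prove convergence to zero for bounded $f$ with $\E[f|\Sigma]=0$. In that case $S_if\to0$ almost everywhere, so $Y_1/N\to0$ almost everywhere. Finally, $|Y_2|+|Y_3|\le(|B_j|+j)\|f\|_\infty=o(N)$.
\end{pf}

In applications the data are chosen in the order
\begin{equation}\label{order}
B_1,\quad B_2,\quad(n_1,a_{1,\cdot}),\quad B_3,\quad(n_2,a_{2,\cdot}),\quad B_4,\quad\dots
\end{equation}
Both the spacing condition and the condition on $n_j$ can then be met, provided that sets $B$ with arbitrarily small $d(\beta_B)$ are available.

\section{Ergodic theorems}\label{ergodic}

We begin with the general existence theorem. Here $|F|$ denotes left Haar measure.

\begin{theorem}\label{groups}
Let $G$ be a locally compact second countable group. There are compact sets $F_1\subseteq F_2\subseteq\cdots$ of positive measure with union $G$ and the following property. For every measurable, measure preserving action of $G$ on a standard probability space and every $f\in L^1$,
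\[
\frac1{|F_j|}\int_{F_j}f(g^{-1}x)\,dg\longrightarrow\E[f|\Sigma](x)\quad\text{for almost every }x .
\]
The associated maximal operator is of weak type $(1,1)$, with an absolute constant.
\end{theorem}

\begin{pf}
If $G$ is compact, take $F_j=G$. Otherwise fix a countable dense subgroup $\Gamma$, a compact neighbourhood $V$ of the identity, and compact sets $C_j$ with union $G$. Put $F_0:=\emptyset$ and $\cA_j:=\{\delta_e\}$. By Lemma \ref{sets} we can recursively choose finite sets $B_j\subseteq\Gamma$ such that
\begin{itemize}
\item the stages $(\cA_j,\beta_{B_j})$ are well spaced,
\item the translates $bV$, $b\in B_j$, are disjoint, and
\item $|B_jV|\ge2^j|F_{j-1}\cup C_j|$,
\end{itemize}
where $F_j:=B_jV\cup F_{j-1}\cup C_j$.

Let $\kappa f:=|V|^{-1}\int_VU_gf\,dg$. The average of $f$ over $B_jV$ equals $U_{\beta_{B_j}}\kappa f$. Since $g\mapsto U_gf$ is continuous in $L^1$, the groups $\Gamma$ and $G$ have the same invariant sets. Also $\|\kappa f\|_1\le\|f\|_1$ and $\E[\kappa f|\Sigma]=\E[f|\Sigma]$. Theorem \ref{main}, applied to $\kappa f$, thus gives both assertions for the sets $B_jV$. The averages over $F_j$ and over $B_jV$ differ by at most $2^{1-j}\|f\|_1$ in $L^1$. These errors are summable, so the assertions hold for $F_j$ as well.
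\end{pf}

For a large class of countable groups we obtain Birkhoff's theorem in its original form. The class contains every countable group with an element of infinite order.

\begin{theorem}\label{enum}
Let $\Gamma$ be a countable group containing an infinite abelian subgroup. There is an enumeration $g_1,g_2,\dots$ of $\Gamma$, without repetitions, such that for every action and every $f\in L^1$,
\[
\frac1N\sum_{n=1}^Nf(g_n^{-1}x)\longrightarrow\E[f|\Sigma](x)\quad\text{for almost every }x,
\]
and the maximal operator is of weak type $(1,1)$. If $\Gamma$ is amenable, the initial segments can in addition be taken to form a right F{\o}lner sequence.
\end{theorem}

\begin{pf}
Let $A$ be an infinite abelian subgroup. We claim that there is a constant $K$ with the following property. For every $n$ and every finite symmetric set $D\ni e$ there are $h_1,\dots,h_n\in A$ such that $h_i^{-1}h_{i'}\notin D$ for $i\ne i'$, and such that the measures $\frac1k\sum_{i\le k}\delta_{h_i}$, $k\le n$, have weak type $K$.

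Suppose first that $A$ does not have finite exponent. Then some $u\in A$ satisfies $u^i\notin D$ for $1\le i\le n$. Otherwise the homomorphism $u\mapsto u^{n!}$ would have finite image, and the exponent would be finite. Take $h_i=u^i$. By \eqref{hopf} we may take $K=1$.

If $A$ has finite exponent, it contains an infinite elementary abelian $q$-group for some prime $q$. This group has a subgroup of finite index that meets $D$ only in $e$. Enumerate that subgroup so that for every $k$ the first $q^k$ elements form a subgroup. The averages over these subgroups are conditional expectations on decreasing $\sigma$-algebras. The average of $|f|$ over any initial segment is at most $q$ times one of them. By Doob's inequality we may take $K=q$. This proves the claim.

We now make the choices in the order \eqref{order}, taking the sets $B_j$ from Lemma \ref{sets}. In the $j$-th segment apply the claim with $n=n_j$ and $D=B_jB_j^{-1}$, so that the sets $h_iB_j$ are disjoint. Put $a_{j,i}:=c_jh_i$, where $c_j$ is chosen so that none of the sets $c_jh_iB_j$ contains an earlier term. The factor $c_j$ does not affect the weak type. As the extra term take the first element not yet listed, with respect to some fixed enumeration of $\Gamma$. Every element is then listed exactly once, and Proposition \ref{concat} applies.

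If $\Gamma$ is amenable, choose the $B_j$ along a right F{\o}lner sequence instead. Up to $o(N)$ elements, the first $N$ terms are then a disjoint union of left translates of sets $B_j$ with $j$ large. So they form a right F{\o}lner sequence.
\end{pf}

We return to the setting of the introduction, with $E$ countable. Call $\omega\in E^{\mathbb N_0}$ \emph{universal} if \eqref{birk} holds for every family $(T_y)_{y\in E}$ of measure preserving transformations of every probability space. The next theorem is a deterministic counterpart of \cite[Theorem 4.3]{LPZ22}.

\begin{theorem}\label{words}
For an irreducible stationary Markov chain with countable state space the following statements are equivalent:
\begin{enumerate}[(i)]
\item The chain is strictly irreducible.
\item There is a universal sequence that is admissible and generic.
\item There is a universal sequence that is admissible.
\end{enumerate}
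\end{theorem}

\begin{pf}
$(i)\Rightarrow(ii)$: Fix an admissible generic sequence $\xi$. Call a prefix $\xi[0,n)$ a \emph{loop} if $n\ge1$ and $\xi_n=\xi_0$. There are infinitely many loops, and any concatenation of loops is admissible. For a loop $v$ let $B(v)\subseteq E^*$ be the set of its proper prefixes, including the empty word. By Proposition \ref{generic}, $d(\beta_{B(v)})\to0$ as $|v|\to\infty$. We take
\[
\omega:=v_1^{n_1}v_2^{n_2}v_3^{n_3}\cdots
\]
with loops $v_j$ of increasing length.

The sequence of prefixes of $\omega$ has the form required in Proposition \ref{concat}, with no extra terms and with
\[
B_j=B(v_j),\qquad a_{j,i}=v_1^{n_1}\cdots v_{j-1}^{n_{j-1}}v_j^{\,i-1}.
\]
Each $\cA_j$ has weak type $1$, by \eqref{hopf} for the operator $U_{v_j}$. Choosing the $v_j$ and $n_j$ in the order \eqref{order}, we meet the remaining hypotheses. Hence $\omega$ is universal.

The frequency of any fixed word in $v_j$ converges to its frequency in $\xi$. Moreover $|v_j|\to\infty$, while $|v_j|$ is negligible compared with the length of the part of $\omega$ that precedes the first copy of $v_j$. So $\omega$ is generic.

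\medskip
$(ii)\Rightarrow(iii)$ is trivial.

\medskip
$(iii)\Rightarrow(i)$: We adapt the two-point construction of \cite{LPZ22}. Suppose that $B$ is deterministic and different from $\emptyset$ and $E$. On $\mathbb Z/3\mathbb Z$ with the uniform measure define
\[
T_yx:=x+\pi(y,B)-\one_B(y).
\]
By irreducibility some $T_y$ is not the identity, so $\Sigma$ is trivial. For admissible $\omega$ we have $\pi(\omega_i,B)=\one_B(\omega_{i+1})$, and therefore $T_\omega^ix=x+\one_B(\omega_i)-\one_B(\omega_0)$. Every orbit thus omits one of the three points. So \eqref{birk} fails for the indicator function of a point.
\end{pf}

Applied to a fair coin, the theorem gives a normal binary sequence along which Birkhoff's theorem holds for every pair of measure preserving transformations. The non-backtracking chain on the generators of a non-abelian free group of finite rank and their inverses is strictly irreducible, since any two letters have a common predecessor. So there is a single geodesic ray in the free group along which Birkhoff's theorem holds for all actions. Moreover, by Proposition \ref{generic} and Corollary \ref{subseq}, \emph{every} generic path of a strictly irreducible chain satisfies \eqref{birk} along a subsequence of times that does not depend on the transformations.

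\medskip

Finally we consider the integrated averages $M_jf=\int f\circ T^j_\omega\,d\nu(\omega)$. By \cite[Theorem 5.2]{LPZ22} their Ces\`aro means converge almost everywhere for $f\in L\log L$, and for finitely many states $f\in L^1$ suffices. For infinitely many states the assumption cannot be weakened. The construction is in the spirit of \cite{BD63}.

\begin{theorem}\label{counter}
Let $\varphi\colon[0,\infty)\to[0,\infty)$ be nondecreasing with $\varphi(t)=o(\log t)$ as $t\to\infty$. There are a strictly irreducible reversible Markov chain with countable state space, an ergodic family of invertible measure preserving transformations of $[0,1)$, and an integrable function $f\ge0$ with $\int f\varphi(f)<\infty$, such that
\[
\sup_n\frac1n\sum_{j<n}M_jf=\infty\quad\text{almost everywhere.}
\]
\end{theorem}

\begin{pf}
For $r\ge1$ let $L_r$ be a large integer, and put $N_r:=L_r2^{L_r}+1$ and $c_r:=r2^r/L_r$. Since $\varphi(N_r)=o(L_r)$, we can arrange that $c_r(1+\varphi(N_r))\le2^{-r}$. Then
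\[
f:=\sup_r\,c_rN_r\one_{[0,1/N_r)}
\]
satisfies $\int f(1+\varphi(f))\le\sum_rc_r(1+\varphi(N_r))\le1$.

Fix $r$ and write $L=L_r$ and $N=N_r$. Cut $[0,1)$ into $N$ intervals of equal length. Let $I_0:=[0,1/N)$, and divide the other intervals into $L$ classes of $2^L$ intervals each. Let $E_r$ be the set of tuples $y=(I_1,\dots,I_{2^L-1})$ of distinct intervals such that $I_j$ is in the $l$-th class whenever $2^{l-1}\le j<2^l$. For such $y$, let $T_y$ translate $I_j$ onto $I_{j-1}$ for $j\ge1$, translate $I_0$ onto $I_{2^L-1}$, and fix all other points.

Let $E$ be the disjoint union of the sets $E_r$, and let $m$ distribute the mass $2^{-r}$ uniformly over $E_r$. Put $\varepsilon_y:=2^{-L_r-1}$ for $y\in E_r$, and
\[
\pi(y,z):=(1-\varepsilon_y)\one_{\{y=z\}}+\frac{\varepsilon_y\,\varepsilon_z\,m(z)}{\sum_{z'}\varepsilon_{z'}m(z')} .
\]
This chain is reversible with respect to $m$. It is strictly irreducible, as all entries of $\pi$ are positive. A set invariant under all $T_y$ has the same measure in each of the $N_r$ intervals, for every $r$. So the family is ergodic.

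Now let $x\ge1/N_r$ lie in an interval of the $l$-th class, and let $2^{l-1}\le j<2^l$. By symmetry, a fraction $2^{-L}$ of the states $y\in E_r$ have $x\in I_j$, and for these $f(T_y^jx)\ge c_rN$. Started in such a state, the chain stays there for $j$ steps with probability at least $(1-\varepsilon_y)^j\ge\frac12$. Consequently
\[
M_jf(x)\ge\tfrac12\cdot2^{-r}\cdot2^{-L}\cdot c_rN\ge\frac r2 .
\]
The Ces\`aro mean of order $n=2^l$ at $x$ is thus at least $r/4$. Every $x>0$ satisfies $x\ge1/N_r$ for all large $r$, and the theorem follows.
\end{pf}

\textbf{Outlook.} The sets in Theorems \ref{groups} and \ref{enum} are constructed for the purpose. We claim nothing about the full sequence of balls of a word metric, where \cite{Tao15} shows that the $L^1$ theory can fail.

We have not proved Theorem \ref{enum} for infinite groups all of whose abelian subgroups are finite, such as Tarski monsters. For them we obtain only the sparse sequence of Theorem \ref{groups}. By Proposition \ref{concat} it would suffice to find in such a group arbitrarily long, well separated sequences whose initial averages have uniformly bounded weak type. We do not know whether these exist.

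\begin{thebibliography}{LPRW94}
\small
\bibitem[BJR92]{BJR92} A. Bellow, R. Jones and J. Rosenblatt, Almost everywhere convergence of weighted averages, \emph{Math. Ann.} 293 (1992).
\bibitem[BD63]{BD63} D. Blackwell and L. Dubins, A converse to the dominated convergence theorem, \emph{Illinois J. Math.} 7 (1963).
\bibitem[BN13]{BN13} L. Bowen and A. Nevo, von Neumann and Birkhoff ergodic theorems for negatively curved groups, arXiv:1303.4109.
\bibitem[Buf00]{Buf00} A. I. Bufetov, Operator ergodic theorems for actions of free semigroups and groups, \emph{Funct. Anal. Appl.} 34 (2000).
\bibitem[Buf02]{Buf02} A. I. Bufetov, Convergence of spherical averages for actions of free groups, \emph{Ann. of Math.} 155 (2002).
\bibitem[BKS18]{BKS18} A. I. Bufetov, A. Klimenko and C. Series, Convergence of spherical averages for actions of Fuchsian groups, arXiv:1805.11743.
\bibitem[CO60]{CO60} R. V. Chacon and D. S. Ornstein, A general ergodic theorem, \emph{Illinois J. Math.} 4 (1960).
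\bibitem[Chr88]{Chr88} M. Christ, Weak type $(1,1)$ bounds for rough operators, \emph{Ann. of Math.} 128 (1988).
\bibitem[Kak51]{Kak51} S. Kakutani, Random ergodic theorems and Markoff processes with a stable distribution, \emph{Proc. Second Berkeley Symposium} (1951).
\bibitem[Kre85]{Kre85} U. Krengel, \emph{Ergodic Theorems}, de Gruyter, 1985.
\bibitem[LPRW94]{LPRW94} M. Lacey, K. Petersen, D. Rudolph and M. Wierdl, Random ergodic theorems with universally representative sequences, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 30 (1994).
\bibitem[LaV11]{LaV11} P. LaVictoire, Pointwise convergence for subsequences of weighted averages, \emph{Colloq. Math.} 124 (2011).
\bibitem[Lin01]{Lin01} E. Lindenstrauss, Pointwise theorems for amenable groups, \emph{Invent. Math.} 146 (2001).
\bibitem[LPZ22]{LPZ22} P. Lummerzheim, F. Pogorzelski and E. Zimmermann, Strict irreducibility of Markov chains and ergodicity of skew products, arXiv preprint (2022).
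\bibitem[Nev06]{Nev06} A. Nevo, Pointwise ergodic theorems for actions of groups, arXiv:math/0601222.
\bibitem[NS94]{NS94} A. Nevo and E. M. Stein, A generalization of Birkhoff's pointwise ergodic theorem, \emph{Acta Math.} 173 (1994).
\bibitem[Ryll55]{Ryll55} C. Ryll-Nardzewski, On the ergodic theorems III. The random ergodic theorem, \emph{Studia Math.} 14 (1955).
\bibitem[SS26]{SS26} D. Spector and C. B. Stockdale, The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$, arXiv:2609.05377.
\bibitem[Tao15]{Tao15} T. Tao, Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group, \emph{Forum Math. Sigma} 3 (2015).
\end{thebibliography}

\end{document}
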